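\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Sol}{Sol}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

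\title[Volume growth and dimensional reduction]
{Volume Growth and Dimensional Reduction in Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g(t)$ be an immortal Ricci flow on a closed manifold of any dimension, with no assumption on its curvature or diameter. If a blowdown limit is $k$-dimensional then the local volume at scale $\sqrt t$ is at least of order $t^{k/2}$. If it is exactly of this order then the limit is an expanding soliton.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow that exists for all positive time is expected to settle into a self-similar geometry. The difficulty in proving this is that the rescaled metrics $g(t)/t$ usually collapse. The limit then lives on a space of lower dimension, and the standard monotonic quantities diverge.

In dimension three, Hamilton \cite{Ha} and Perelman \cite{P2} showed that the noncollapsed part becomes hyperbolic. Lott \cite{L1} showed that collapsed limits are modeled on expanding solitons, when the curvature is $O(t^{-1})$ and the diameter is $O(t^{1/2})$. Bamler \cite{B3} proved that the curvature bound always holds. Lott \cite{L2} has recently proved the diameter bound for manifolds of type $\R^3$, $\Nil$ and $\Sol$.

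The method of \cite{L1} is to use the local symmetries produced by collapse with bounded curvature, and to construct an expanding entropy on the orbit space. In higher dimensions there are results for homogeneous flows \cite{BL}, for flows with nilpotent symmetry \cite{Gi,GS,Wo}, and under curvature and diameter bounds \cite{Hu}; see also the announcement in \cite[Section 6]{LT}. However, from dimension four on the curvature bound is false. It fails for a $K3$ surface, and for an elliptic surface with singular fibers. Such collapse has been analyzed for the K\"ahler--Ricci flow, starting with Song and Tian \cite{ST1,ST2}, where algebraic geometry supplies the base. For a general flow, Bamler \cite{BS} showed that the noncollapsed blowdown limits are singular Einstein spaces. His theory does not apply to the collapsed ones.

In this paper we prove a soliton theorem for collapsed limits, in all dimensions, without assuming a curvature bound, a diameter bound, a symmetry or a complex structure. Throughout, $g(\cdot)$ is a smooth Ricci flow on a closed connected $n$-manifold $M$, defined for $t\in[0,\infty)$.

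We say that metric spaces with probability measures converge if they embed isometrically in one complete separable space, in which the measures converge weakly. The limit space is the support of the limit measure. We put
\[
\dim(X,d,\nu)=\int_X\liminf_{r\to0}\frac{\log\nu(B(z,r))}{\log r}\,d\nu(z).
\]

\begin{definition}\label{def}
Given $s_j\to\infty$ and $x_j\in M$, put $g_j(t)=s_j^{-1}g(s_jt)$. Let $\nu^j_t$, $t<1$, be the conjugate heat kernel measures of $g_j$ based at $(x_j,1)$. Suppose that $(M,g_j(t),\nu^j_t)$ converges to $(X_t,d_t,\nu_t)$ for almost every $t\in(0,1)$. We call this family a blowdown limit. Its dimension is $\sup_t\dim(X_t,d_t,\nu_t)$. The local volumes of the sequence are
\[
V_j=\exp\left(-\int_M\log\frac{d\nu^j_{1/2}}{\dvol_{g(s_j/2)}}\,d\nu^j_{1/2}\right).
\]
\end{definition}

By Bamler's compactness theorem \cite[Section 7]{BC}, any sequence $(x_j,s_j)$ has a subsequence with a blowdown limit. For collapse with bounded curvature, its dimension is that of the orbit space. Jensen's inequality gives $V_j\le\vol(M,g(s_j/2))$. By \cite{BH}, $V_j$ is comparable to the unrescaled volume of a ball of radius $C(n)\sqrt{s_j}$ that carries most of $\nu^j_{1/2}$. If the limit has dimension $k$ then one can think of $s_j^{-k/2}V_j$ as the unrescaled volume of a collapsing fiber.

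\begin{theorem}\label{main}
Suppose that a blowdown limit has dimension $k>0$. \\
1. There is some $c>0$ so that $V_j\ge c\,s_j^{\lceil k\rceil/2}$ for all large $j$. \\
2. If $V_j=O(s_j^{k/2})$ then $k$ is an integer and the limit is an expanding soliton, in the following sense. After passing to a subsequence, there are solutions $\mu^j_t=e^{-f_j}\dvol$ of the conjugate heat equation of $g_j$, of mass one, with these properties.
\begin{enumerate}
\item[(a)] There is a single space $(X,d,\mu)$ so that, whenever $X_t$ is defined,
\[
\lim_{j\to\infty}\left(M,\frac{g_j(t)}{t},\mu^j_t\right)=(X,d,\mu)
\]
and $(X_t,d_t)$ is isometric to $(X,\sqrt t\,d)$.
\item[(b)] For each $[a,b]\subset(0,1)$ there are measurable fields $P_j$ of orthogonal projections of rank $k$ so that
\begin{equation}\label{sol}
\lim_{j\to\infty}\int_a^b\int_M\Big|\Ric_{g_j}+\nabla^2f_j+\frac1{2t}P_j\Big|^2\,d\mu^j_t\,dt=0.
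\end{equation}
Their images contain the noncollapsed directions: if $u_j$ are uniformly bounded solutions of the heat equation of $g_j$ on $[a/2,b]$ then $\int_a^b\int_M|\nabla u_j-P_j\nabla u_j|^2\,d\mu^j_t\,dt\to0$.
\end{enumerate}
\end{theorem}

Thus the volume of the fibers cannot go to zero, and unless it goes to infinity, the limit is self-similar. Equation (\ref{sol}) says that the flow is expanding along the base and steady along the fibers. It is the counterpart of the harmonic-Einstein equations in \cite[Section 4]{L1}, for which the Ricci tensor is $-\frac1{2t}$ times the horizontal projection.

\begin{corollary}\label{cor1}
If $k>0$ and $\vol(M,g(t))=O(t^{k/2})$ then every blowdown limit has dimension at most $k$, and every blowdown limit of dimension $k$ is an expanding soliton.
\end{corollary}

The volume hypothesis always holds with $k=n$, which corresponds to the noncollapsed case. At the other extreme we obtain the following.

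\begin{corollary}\label{cor2}
If $\vol(M,g(t))=o(t^{1/2})$ then $\pi_1(M)$ is virtually nilpotent. If in addition $M$ is aspherical then the sectional curvatures are $O(t^{-1})$, the diameter is $o(t^{1/2})$ and $M$ is diffeomorphic to an infranilmanifold.
\end{corollary}

\begin{remark}
The exponent in Theorem \ref{main} is sharp for every $k$. It is attained by a locally homogeneous $\Sol$-flow when $k=1$, which shows that Corollary \ref{cor2} is sharp too. For $k\ge2$ it is attained by the product of a hyperbolic $k$-manifold and a Ricci-flat manifold. It is also the exponent of a K\"ahler--Ricci flow with semiample canonical bundle, where $k$ is twice the Kodaira dimension \cite{ST2}.
\end{remark}

\begin{remark}
We make no claim of self-similarity when $s_j^{-k/2}V_j\to\infty$. This case occurs, for example on the product of a hyperbolic surface and a $\Nil$-manifold. We also do not prove that $X$ is smooth, or that it is independent of the sequence.
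\end{remark}

The main tool is a new monotonic quantity
\[
\Omega=\frac12(H+tF)-\Phi .
\]
Here $H$ is the entropy of a solution of the conjugate heat equation, $F$ is Perelman's functional \cite{P1}, and $\Phi$ is a smoothed version of the logarithm of the number of balls of radius $t^{1/4}$ needed to cover $M$. Like Lott's modification of the Feldman--Ilmanen--Ni entropy \cite{FIN,L1}, it can stay bounded during a collapse. Its definition involves neither a fibration nor the number $k$.

The following heuristic explains the scale $t^{1/4}$. Suppose that the metric grows like $t^{a_i}$ in the $i$-th direction. The evolution equation for $F$ forces $\sum a_i^2=\sum a_i$. Then $H\approx\frac12\sum a_i^2\log t$, while $\Phi\approx\frac12\sum(a_i-\frac12)_+\log t$. Now
\[
\Big(a-\frac12\Big)_+\le\frac{a^2}2,
\]
with equality exactly when $a=0$ or $a=1$. These are the two eigenvalues of $P_j$. The idea of bounding the growth of information by expansion rates is that of Ruelle's inequality \cite{Rue}.

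The other tools are the heat kernel estimates of Hein--Naber \cite{HN} and Bamler \cite{BH}. We detect the noncollapsed directions with the Fisher metric of the heat kernel, which is estimated in \cite{BH} and studied by Chow and Koirala \cite{CK}.

The paper is organized as follows. Section \ref{s2} collects the heat kernel estimates. In Section \ref{s3} we define $\Omega$ and prove its monotonicity. Part 1 of Theorem \ref{main} is proved in Section \ref{s4} and part 2 in Section \ref{s5}. Corollary \ref{cor1} is immediate from the theorem. Corollary \ref{cor2} is proved in Section \ref{s6}.

\section{Heat Kernels and Ricci Flow}\label{s2}

In this section we fix notation and recall estimates that hold on every Ricci flow, collapsed or not.

Put $\Box=\partial_t-\Delta$. Let $K(x,t;y,s)$ be its heat kernel and put $d\nu_{x,t;s}=K(x,t;\cdot,s)\dvol_{g(s)}$. A {\em conjugate heat flow} on $[0,T)$ is a family of probability measures $d\mu_t=e^{-f}\dvol_{g(t)}$, with $f$ smooth, such that $\mu_s=\int\nu_{x,t;s}\,d\mu_t(x)$ for $s<t$. Then $\frac d{dt}\int u\,d\mu_t=\int\Box u\,d\mu_t$. We write $\|\cdot\|$ and $\|\cdot\|_4$ for the norms of $L^2(\mu_t)$ and $L^4(\mu_t)$, and identify symmetric $2$-tensors with endomorphisms. Put $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$ and
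\[
S=\Ric+\nabla^2f,\qquad H=\int f\,d\mu_t,\qquad F=\int(R+|\nabla f|^2)\,d\mu_t .
\]
From \cite[Section 1]{P1} and the bound $R\ge-\frac n{2t}$,
\begin{equation}\label{HF}
H'=-F,\qquad F'=2\|S\|^2,\qquad -\frac n{2t}\le\int R\,d\mu_t\le F\le\frac n{2(T-t)}.
\end{equation}
In particular $(H+tF)'=2t\|S\|^2$. On $[a,b]\subset(0,T)$, the quantities $|F|$, $\|\nabla f\|$, $\int_a^b\|S\|^2dt$ and the oscillation of $H$ are bounded in terms of $n$, $a$, $b$ and a lower bound for $T-b$. The bound on $R$ also gives $\vol(M,g(t))=O(t^{n/2})$.

After pulling back by the flow of $-\nabla f$, the measure $\mu_t$ is independent of $t$, the metric satisfies $\partial_tg=-2S$, and the heat equation reads $\partial_tu=\Delta_fu$. We call this the {\em fixed-measure gauge}.

Write $\Ent_\nu(\phi)=\int\phi\log\phi\,d\nu-\int\phi\,d\nu\,\log\int\phi\,d\nu$.

\begin{proposition}\label{known}
Put $\nu=\nu_{x,t;s}$ and $h=t-s$. \\
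1. \cite{HN} We have $\Var_\nu(\phi)\le2h\int|\nabla\phi|^2d\nu$. If $\phi>0$ then $\Ent_\nu(\phi)\le h\int\phi^{-1}|\nabla\phi|^2d\nu$. \\
2. \cite[Section 3]{BH} There is a point $z$, called a center of $\nu$, with $\int d_s(z,\cdot)^2d\nu\le C_nh$. \\
3. \cite[Section 4]{BH} For a unit vector $v\in T_xM$,
\[
\int(\partial_v\log K)^2\,d\nu\le\frac1{2h},\qquad\int(\partial_v\log K)^4\,d\nu\le\frac{C(n)}{h^2}.
\]
4. \cite{Zh} If $\Box u=0$ and $0<u\le1$ on $M\times(s,t]$ then $\sqrt{\log(1/u)}$ is $\frac1{2\sqrt h}$-Lipschitz at time $t$.
\end{proposition}

If $\Box u=0$ then $\Box|\nabla u|^2=-2|\nabla^2u|^2$, so Lipschitz bounds are preserved. By part 3, $|\nabla u|(\cdot,t)\le(2h)^{-1/2}\sup|u(\cdot,s)|$.

In the setting of Definition \ref{def}, let $z_j(t)$ be a center of $\nu^j_t$ and let $B_j(t,r)$ be the $g_j(t)$-ball of radius $r$ around it. If $\alpha^j$ are probability measures on the slices at times $t_j$, their {\em escaping mass} is
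\[
\lim_{r\to\infty}\limsup_{j\to\infty}\alpha^j(M-B_j(t_j,r)).
\]
It vanishes for $\nu^j_{t_j}$. We write $\alpha^j\ll\gamma^j$ if $\gamma^j(E_j)\to0$ implies $\alpha^j(E_j)\to0$.

\begin{lemma}\label{contig}
Let $\alpha^j$ and $\gamma^j$ be conjugate heat flows of $g_j$. Suppose that $\alpha^j_{t_j}$ has escaping mass at most $\eps$, and that $\liminf_j\gamma^j_{t_j}(B_j(t_j,r_0))>0$ for some $r_0$. If $\inf_j(t_j-t_j')>0$ and $\gamma^j_{t'_j}(E_j)\to0$ then $\limsup_j\alpha^j_{t'_j}(E_j)\le\eps$.
\end{lemma}
\begin{proof}
Put $u_j(y)=\nu_{y,t_j;t_j'}(E_j)$. As $\int u_j\,d\gamma^j_{t_j}\to0$, the infimum of $u_j$ on $B_j(t_j,r_0)$ goes to zero. By Proposition \ref{known}.4, $u_j\to0$ uniformly on $B_j(t_j,r)$ for each $r$. Now integrate against $\alpha^j_{t_j}$.
\end{proof}

\section{A Two-Scale Entropy}\label{s3}

In this section we define $\Phi$ and $\Omega$ and prove the monotonicity formula. We then derive two properties that will be used when $\Omega$ is almost constant. From information theory we need only the chain rule, the data processing inequality and Pinsker's inequality \cite{CT}.

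\subsection{The $\Phi$-functional}

Fix a metric on $M$ and a probability measure $\mu$ with smooth positive density. A {\em channel} consists of a compact metric space $W$, a finite measure $dw$ on $W$, and a continuous family $w\mapsto q(\cdot,w)\in C^\infty(M)$ of positive functions with $\int_Wq(z,w)\,dw=1$ for all $z$. Put $\bar q(w)=\int q(\cdot,w)\,d\mu$ and
\[
I(q)=\iint q\log\frac q{\bar q}\,dw\,d\mu,\qquad\cJ=\int\frac{\nabla q\otimes\nabla q}{q}\,dw,\qquad J(q)=\int\tr\cJ\,d\mu .
\]
One picks $z$ according to $\mu$ and observes $w$ with density $q(z,\cdot)$. Then $I$ is the mutual information of $z$ and $w$, and $\cJ$ is the Fisher metric.

\begin{definition}
For $\sigma>0$, put $\Phi(\mu,\sigma)=\sup_q\,(I(q)-\sigma J(q))$.
\end{definition}

This is finite by the logarithmic Sobolev inequality on $M$, and nonincreasing in $\sigma$. It is unchanged if the metric and $\sigma$ are multiplied by the same constant. Along a conjugate heat flow we write $\Phi(t,\sigma)$ for $\Phi(\mu_t,\sigma)$, computed with $g(t)$.

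The heat kernel gives an example of a channel. Put
\[
B_h(x,t)=2h\int\nabla_x\log K\otimes\nabla_x\log K\,d\nu_{x,t;t-h}.
\]
By Proposition \ref{known}.3, its eigenvalues satisfy $1\ge\beta_1\ge\dots\ge\beta_n\ge0$. We put $\beta_{n+1}=0$. With $\KL$ denoting relative entropy, put
\[
D(t,\sigma)=\int\KL(\nu_{x,t+\sigma;t}\,|\,\mu_t)\,d\mu_{t+\sigma}(x),\qquad\Lambda(t,h)=\int\tr B_h(\cdot,t+h)\,d\mu_{t+h}.
\]
Since $\Box(u\log u)=-|\nabla u|^2/u$ when $\Box u=0$, we have
\begin{equation}\label{dD}
\partial_\sigma D(t,\sigma)=-\frac{\Lambda(t,\sigma)}{2\sigma},\qquad0\le\Lambda\le n .
\end{equation}
If $\mu$ is a conjugate heat kernel based at time $T$ then $D(t,\sigma)\to0$ as $\sigma\to T-t$.

\begin{lemma}\label{PhiD}
$\Phi(t,\sigma)\le D(t,\sigma)\le\Phi(t+\sigma,\sigma)+\frac n2$.
\end{lemma}
\begin{proof}
Let $q$ be a channel at time $t$. Let $\tilde q(\cdot,w)$ be its evolution by the heat equation to time $t+\sigma$. For each $w$,
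\[
\Ent_{\mu_t}(q)=\int\Ent_{\nu_{x,t+\sigma;t}}(q)\,d\mu_{t+\sigma}(x)+\Ent_{\mu_{t+\sigma}}(\tilde q).
\]
Integrate over $W$. The first term on the right contributes at most $\sigma J(q)$, by Proposition \ref{known}.1. The second contributes $I(\tilde q)$, which is at most $D(t,\sigma)$ by the data processing inequality.

For the other bound, the channel $q(x,w)=K(x,t+\sigma;w,t)$, with $W=M$, has $I=D(t,\sigma)$ and $\sigma J=\frac12\Lambda(t,\sigma)$.
\end{proof}

\subsection{Monotonicity}

To compare different times, we transport a channel by the flow of $-\nabla f$ and let it diffuse at the rate at which $\sigma$ changes.

\begin{proposition}\label{var}
Let $\sigma(t)$ be smooth and positive on $[a,b]$, with $\sigma'$ nowhere zero. Put
\[
c(t)=\frac{\sigma(1+\sigma')^2}{2\sigma'}.
\]
If a family of channels satisfies $\partial_tq=-\sigma'\Delta_fq$ in the fixed-measure gauge then
\begin{equation}\label{square}
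\frac d{dt}(I-\sigma J)=c\,\|S\|^2-2\sigma\sigma'\iint\Big|\nabla^2\log q-\frac{1+\sigma'}{2\sigma'}S\Big|^2q\,dw\,d\mu .
\end{equation}
Consequently, if $t_+$ is the endpoint at which $\sigma$ is larger and $t_-$ is the other one,
\begin{equation}\label{transport}
\Phi(t_+,\sigma(t_+))\le\Phi(t_-,\sigma(t_-))+\int_a^b|c|\,\|S\|^2\,dt .
\end{equation}
\end{proposition}
\begin{proof}
The measure $\mu$ and the function $\bar q$ are constant in time, so $I'=\sigma'J$. For a fixed metric, Bochner's formula shows that along $\partial_tq=\Delta_fq$ the derivative of $\int q^{-1}|\nabla q|^2d\mu$ is
\[
-2\int\left(|\nabla^2\log q|^2+S(\nabla\log q,\nabla\log q)\right)q\,d\mu ;
\]
see \cite[Section 5.7]{BGL}. The variation $\partial_tg=-2S$ contributes $2\int\langle S,\cJ\rangle d\mu$ to $J'$. Hence
\[
(I-\sigma J)'=-\sigma J'=-2\sigma(1+\sigma')\int\langle S,\cJ\rangle\,d\mu-2\sigma\sigma'\iint|\nabla^2\log q|^2q\,dw\,d\mu .
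\]
Differentiating $\int q\,dw=1$ twice gives
\begin{equation}\label{mean}
\int(\nabla^2\log q)\,q\,dw=-\cJ .
\end{equation}
Completing the square now gives (\ref{square}).

The equation for $q$ is parabolic in the direction from $t_+$ to $t_-$. It preserves positivity and the condition $\int q\,dw=1$. So we can start from any channel at $t_+$ and integrate (\ref{square}), which gives (\ref{transport}).
\end{proof}

\begin{definition}
For $t>1$ and $p\in[\frac14,\frac12]$, put
\[
\Omega_p(\mu_t)=\frac1{4p}(H+tF)-\Phi(t,t^p-1),\qquad\Omega=\Omega_{1/2}.
\]
\end{definition}

\begin{theorem}\label{mono}
Along any conjugate heat flow, $\Omega_p$ is nondecreasing. There is a constant $C_0$, depending only on $g|_{[0,3]}$, so that $\Omega_p(\mu)\ge-C_0$ for every $p\in[\frac14,\frac12]$ and every smooth positive probability measure $\mu$ on a slice at a time $t\ge3$.
\end{theorem}
\begin{proof}
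Take $\sigma=t^p-1$ and put $x=t^{-p}$. Then $\sigma'\le x/2$, so
\[
c\le\frac t{2p}(1-x)\Big(1+\frac x2\Big)^2\le\frac t{2p}.
\]
As $(H+tF)'=2t\|S\|^2$, monotonicity follows from (\ref{transport}).

For the lower bound, evolve $\mu$ back to time $2$. The density of $\mu_2$ lies between the minimum and the maximum of $K(\cdot,3;\cdot,2)$. This bounds $H(\mu_2)$ and $D(2,2^{1/4}-1)$. Lemma \ref{PhiD} and (\ref{HF}) then bound $\Omega_p(\mu_2)$ from below.
\end{proof}

\begin{remark}
A channel decomposes $\mu$ into the probability measures $\mu_w=q\mu/\bar q$, and
\[
\tfrac12(H+tF)-I+\sigma J=\tfrac12\big((t-2\sigma)F(\mu)-H(\mu)\big)+\int\big(\sigma F(\mu_w)+H(\mu_w)\big)\,\bar q\,dw .
\]
Up to normalization, this is half of the expander entropy \cite{FIN} of $\mu$ plus the average of Perelman's shrinker entropy \cite{P1} of the pieces. The normalizing terms $\frac n4\log t$ and $-\frac n2\log\sigma$ cancel when $\sigma=\sqrt t$.
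\end{remark}

\subsection{Decompositions and almost optimal channels}

Let $\chi:M\to(0,1)$ be smooth. Put $\theta=\int\chi\,d\mu$, $\mu'=\chi\mu/\theta$ and $\mu''=(1-\chi)\mu/(1-\theta)$. The pair $(\chi,1-\chi)$ is a channel with two outputs. With $\ent(x)=-x\log x-(1-x)\log(1-x)$, it has
\[
I_\chi=\ent(\theta)-\int\ent(\chi)\,d\mu,\qquad J_\chi=\int\frac{|\nabla\chi|^2}{\chi(1-\chi)}\,d\mu .
\]

\begin{lemma}\label{split}
$\frac12I_\chi\le\theta\,\Omega(\mu')+(1-\theta)\,\Omega(\mu'')-\Omega(\mu)\le\frac12(I_\chi+tJ_\chi)$.
\end{lemma}
\begin{proof}
Let a bar denote the average over $\mu'$ and $\mu''$ with weights $\theta$ and $1-\theta$. Direct calculation gives $\overline H=H(\mu)-I_\chi$ and $\overline F=F(\mu)+J_\chi$.

If one channel $q$ is used for both $\mu'$ and $\mu''$ then $\overline J=J(q)$ and, by the chain rule, $\overline I\ge I(q)-I_\chi$. Conversely, channels $q'$ and $q''$ for $\mu'$ and $\mu''$ combine to the channel $(\chi q',(1-\chi)q'')$ for $\mu$, defined on the disjoint union of their output spaces. It has $I=I_\chi+\overline I$ and $J=J_\chi+\overline J$. Thus
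\[
\Phi(\mu,\sigma)-I_\chi\le\overline\Phi\le\Phi(\mu,\sigma)-I_\chi+\sigma J_\chi .
\]
The lemma follows, since $\sigma=\sqrt t-1\le t/2$.
\end{proof}

The next lemma says that an almost optimal channel sees the gradient of every function that is regular at scale one.

\begin{lemma}\label{opt}
For each $\eps>0$ there is a $\delta>0$, depending only on $\eps$, with the following property. If $\sigma\le\delta$ and $I(q)-\sigma J(q)\ge\Phi(\mu,\sigma)-\delta$ then for all $u\in C^\infty(M)$,
\[
\int(g-2\sigma\cJ)(\nabla u,\nabla u)\,d\mu\le\eps\left(\|\nabla u\|_4^2+\|\Delta_fu\|^2\right).
\]
\end{lemma}
\begin{proof}
For a function $\phi$, put $\phi_w=\int\phi\,q\,d\mu/\bar q(w)$ and $v(\phi)=\iint|\phi-\phi_w|^2q\,dw\,d\mu$. Suppose that $\phi$ is real with $|\phi|\le1$. Compare $q$ with the channel $\frac12q\,(1\pm\delta^{1/4}\phi)$ on $W\times\{\pm\}$. By the chain rule and Pinsker's inequality, $I$ increases by at least $\frac12\sqrt\delta\,v(\phi)$. Also, $J$ increases by at most $\sqrt\delta\,(1-\sqrt\delta)^{-1}\|\nabla\phi\|^2$. As $q$ is almost optimal and $v(\phi)\le1$,
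\begin{equation}\label{poinc}
v(\phi)\le2\sigma\|\nabla\phi\|^2+3\sqrt\delta .
\end{equation}

Put $E=\|\nabla u\|^2$, which we may assume to be positive. Put $\xi=\delta^{1/8}$ and $\omega=\xi/\sqrt{2\sigma E}$. Now take $\phi=e^{i\omega u}$. Applying (\ref{poinc}) to its real and imaginary parts gives $v(\phi)^{1/2}\le\gamma\xi$, where $\gamma=1+3\delta^{1/4}$. The function $\psi=\operatorname{Im}(\phi\,\overline{\phi_w})$ satisfies
\[
|\psi|\le|\phi-\phi_w|,\qquad\langle\nabla\psi,\nabla u\rangle=\omega|\nabla u|^2\operatorname{Re}(\phi\,\overline{\phi_w})\ge\omega|\nabla u|^2(1-|\phi-\phi_w|).
\]
Integration by parts on $M$ gives
\[
\iint\langle\nabla\psi,\nabla u\rangle\,q\,dw\,d\mu=-\iint\psi\left(\langle\nabla\log q,\nabla u\rangle+\Delta_fu\right)q\,dw\,d\mu .
\]
Put $Q=2\sigma\int\cJ(\nabla u,\nabla u)\,d\mu$. Dividing by $\omega$ and using the Cauchy--Schwarz inequality,
\[
E\le\gamma\xi\|\nabla u\|_4^2+\gamma\sqrt{EQ}+\gamma\sqrt{2\sigma E}\,\|\Delta_fu\| .
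\]
Since $2\gamma\sqrt{EQ}\le\gamma^2E+Q$ and $E\le\|\nabla u\|_4^2$, the lemma follows.
\end{proof}

\section{Dimension and Volume}\label{s4}

In this section we prove part 1 of Theorem \ref{main}. We first bound the dimension of the limit by the average rank of $B_h$. We then show that a point where $B_h$ has rank $m$ yields a measure that looks $m$-dimensional at arbitrarily small scales, uniformly in $j$. Theorem \ref{mono} is applied to this measure.

In this section and the next, times and norms refer to the rescaled flows $g_j$, but we compute $f$ and $H$ with the {\em unrescaled} volume form. This changes them only by a constant depending on $j$. Thus $H(\nu^j_t)=\log V_j+O(1)$ for fixed $t\in(0,1)$, and
\begin{equation}\label{resc}
\Omega=\tfrac12(H+tF)-\Phi(t,\sigma_j(t)),\qquad\sigma_j(t)=s_j^{-1}(\sqrt{s_jt}-1).
\end{equation}

\subsection{Average rank}

Let $\mu^j$ be conjugate heat flows of $g_j$, all defined on $[0,T)$. For $t\in(0,T)$ and $\delta\in(0,T-t)$, put
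\begin{equation}\label{rank}
\rk(\mu)=\liminf_{\sigma\to0}\ \liminf_{j\to\infty}\ \frac1{\log(1/\sigma)}\int_\sigma^\delta\Lambda_j(t,h)\,\frac{dh}h .
\end{equation}
This does not depend on $\delta$. It does not decrease on passing to a subsequence.

\begin{lemma}\label{rk}
The number $\rk(\mu)$ is independent of $t$. The dimension of a blowdown limit is at most $\rk(\nu)$.
\end{lemma}
\begin{proof}
Fix $t\ne t'$ and let $\sigma$ be small. Apply (\ref{transport}) to the affine function that equals $2\sigma$ at time $t+2\sigma$ and $\sigma$ at time $t'$. Its coefficient $|c|$ is bounded independently of $\sigma$. With Lemma \ref{PhiD} and (\ref{HF}),
\[
D_j(t,2\sigma)\le\Phi_j(t+2\sigma,2\sigma)+\tfrac n2\le\Phi_j(t',\sigma)+C\le D_j(t',\sigma)+C .
\]
By (\ref{dD}) and symmetry, $|D_j(t,\sigma)-D_j(t',\sigma)|$ is bounded independently of $j$ and of small $\sigma$. The integral in (\ref{rank}) is $2D_j(t,\sigma)-2D_j(t,\delta)$, so the first claim follows.

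For the second, let $U$ be the $r$-ball around a center of $\alpha=\nu_{y,t+\sigma;t}$. Then
\[
\alpha(U)\log\frac1{\nu^j_t(U)}\le\KL(\alpha\,|\,\nu^j_t)+\log2,\qquad\alpha(M-U)\le\frac{C_n\sigma}{r^2},
\]
and $U\subset B(z,2r)$ for $z\in U$. Integrating over $y$ gives, for any $L>0$,
\[
\int\min\Big(\log\frac1{\nu^j_t(B(z,2r))},L\Big)\,d\nu^j_t(z)\le D_j(t,\sigma)+\log2+\frac{LC_n\sigma}{r^2}.
\]
By weak convergence the same holds on $X_t$, with radius $3r$ on the left and $\liminf_jD_j$ on the right. By (\ref{dD}), $D_j(t,\delta)$ is bounded. Take $\sigma=r^2/\log(1/r)$ and $L=N\log(1/r)$, and divide by $\log(1/r)$. Let $r\to0$, using Fatou's lemma, and then let $N\to\infty$.
\end{proof}

The use of a flow to carry dimension from one place to another is in the spirit of Bru\`e and Semola \cite{BrS}.

\subsection{Test measures}

The integration by parts in the next proof is Malliavin's criterion for the existence of a density \cite{Ma}.

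\begin{lemma}\label{test}
Given $\eta>0$ there is a $C=C(n,\eta)$ with the following property. Suppose that $\eta\le h\le t\le1$ and that $B_h(y,t)$ has $\beta_m\ge\eta$. Then there is an $\ell\in[C^{-1},\eta/2]$ and, for each $\sigma\in(0,1)$, a smooth positive probability measure $\mu^\circ\le C\nu_{y,t;t-\ell}$ on the slice at time $t-\ell$, with
\[
F(\mu^\circ)\le C,\qquad H(\mu^\circ)\le H(\nu_{y,t;t-\ell})+C,\qquad\Phi(\mu^\circ,\sigma)\ge\frac m2\log\frac1\sigma-C .
\]
\end{lemma}
\begin{proof}
The constants $c$ and $C$ below depend only on $n$ and $\eta$. Let $v_1,\dots,v_m$ be orthonormal eigenvectors for $\beta_1,\dots,\beta_m$. Put $\phi_a=\partial_{v_a}\log K(y,t;\cdot,t-h)$. Let $u_a$ solve the heat equation, with data at time $t-h$ equal to the truncation of $\phi_a$ at $\pm L$. By Proposition \ref{known}.3,
\[
\partial_{v_a}u_b(y,t)=\int\phi_a\,u_b\,d\nu_{y,t;t-h}=\frac{\beta_a}{2h}\delta_{ab}+O(L^{-1}).
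\]
Fix $L=L(n,\eta)$ large. Then the matrix $G=(\langle\nabla u_a,\nabla u_b\rangle)$ satisfies $G(y,t)\ge c$. The map $u=(u_1,\dots,u_m)$ has $|u|+|\nabla u|\le C$ on $[t-\eta/2,t]$.

Write $\nu_\ell=\nu_{y,t;t-\ell}$ and $e(\ell)=\int|\nabla^2u|^2d\nu_\ell$. From $\Box G_{ab}=-2\langle\nabla^2u_a,\nabla^2u_b\rangle$,
\[
\int G\,d\nu_\ell\ge G(y,t)\ge c,\qquad\int_0^{\eta/2}e(\ell)\,d\ell\le C .
\]
By Proposition \ref{known}.1, $\Var_{\nu_\ell}(G)\le C\ell e(\ell)$. Since $\int_0 d\ell/\ell$ diverges, we can choose $\ell\in[C^{-1},\eta/2]$ so that $\ell e(\ell)$ is small enough to give $\int(\det G)^2d\nu_\ell\ge c$. Then also $e(\ell)\le C$.

Let $\mu^\circ$ be the normalization of $(\det G)^2\nu_\ell$, and let $f$ be the potential of $\nu_\ell$. We have $\mu^\circ\le C\nu_\ell$. The bound on $F(\mu^\circ)$ follows from (\ref{HF}), the lower bound on $R$ and $e(\ell)\le C$. By Proposition \ref{known}.1, $\Var_{\nu_\ell}(f)\le C$. Hence
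\[
H(\mu^\circ)\le\int f\,d\mu^\circ\le H(\nu_\ell)+C .
\]

Put $Y_a=\det G\,\sum_b\operatorname{cof}(G)_{ab}\nabla u_b$. For $\psi\in C^1(\R^m)$ we have $Y_a(\psi\circ u)=(\det G)^2(\partial_a\psi)\circ u$. Integrating by parts,
\[
\Big|\int(\partial_a\psi)\circ u\,d\mu^\circ\Big|\le C\sup|\psi|\int(|\nabla^2u|+|\nabla f|)\,d\nu_\ell\le C\sup|\psi| .
\]
So $u_*\mu^\circ$ has a density $\rho$ with bounded $BV$-norm. The Sobolev inequality gives $\int\rho\log\rho\le C$.

Regard $u$ as a map into a large flat $m$-torus $W$. Let $q(z,\cdot)$ be the heat kernel of $W$ at time $\sigma$, centered at $u(z)$. Then $\sigma J(q)\le C$ and $\int q\log q\,dw\ge\frac m2\log\frac1\sigma-C$. As $\bar q$ is a convolution of $\rho$, we have $\int\bar q\log\bar q\,dw\le C$. This gives the bound on $\Phi$.

Finally, to make $\mu^\circ$ positive we replace $(\det G)^2$ by $(\det G)^2+\eps$. For $\eps$ sufficiently small, all of the estimates persist.
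\end{proof}

\begin{proposition}\label{key}
Let $t\in(0,1)$ and let $m\ge1$ be an integer. Suppose that there are $\eta>0$ and $h_j\in[\eta,1-t-\eta]$ so that for large $j$, the set where $B_{h_j}(\cdot,t+h_j)$ has $\beta_m\ge\eta$ has $\nu^j_{t+h_j}$-measure at least $\eta$. Then there are $t_j\in[t,1)$ and measures $\mu_j^\circ$ on the slices at times $t_j$, with no escaping mass, so that
\begin{equation}\label{both}
-C_0\le\Omega(\mu_j^\circ)\le\frac12\log\big(s_j^{-m/2}V_j\big)+C .
\end{equation}
The hypothesis holds for every $t\in(0,1)$ if $\rk(\nu)>m-1$.
\end{proposition}
\begin{proof}
Let $f$ be the potential of $\nu^j_t$. Its mean is $\log V_j+O(1)$ and its variance is bounded. The same is then true of the function $y\mapsto\int f\,d\nu_{y,t+h_j;t}$ with respect to $\nu^j_{t+h_j}$. This function is at least $H(\nu_{y,t+h_j;t})$. So we can choose $y_j\in B_j(t+h_j,C)$ at which $\beta_m\ge\eta$ and $H(\nu_{y_j,t+h_j;t})\le\log V_j+C$.

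Apply Lemma \ref{test} at $(y_j,t+h_j)$. Put $t_j=t+h_j-\ell$ and take $\sigma=\sigma_j(t_j)\le s_j^{-1/2}$. By (\ref{HF}), the resulting measure has $H(\mu_j^\circ)\le\log V_j+C$. It also has $\Phi\ge\frac m4\log s_j-C$. Now (\ref{both}) follows from (\ref{resc}) and Theorem \ref{mono}.

The solution of the heat equation that starts at time $t_j$ from the distance to $z_j(t_j)$ is $1$-Lipschitz and has bounded $\nu^j$-mean. It is therefore bounded at $(y_j,t+h_j)$. Hence $\mu_j^\circ$ has no escaping mass.

The last statement follows from (\ref{rank}) and $\tr B_h\le m-1+n\beta_m$.
\end{proof}

By Lemma \ref{rk}, we can apply Proposition \ref{key} with $m=\lceil k\rceil$. Then (\ref{both}) proves part 1 of Theorem \ref{main}.

\section{Convergence Arguments}\label{s5}

In this section we prove part 2 of Theorem \ref{main}. In Subsection \ref{ss1} we construct conjugate heat flows that live near the basepoints and along which $\Omega$ is almost constant. In Subsection \ref{ss2} we derive the soliton equation. In Subsection \ref{ss3} we integrate it to compare distances at different times.

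We assume that $V_j=O(s_j^{k/2})$, and we pass to subsequences freely. By part 1, $k$ is an integer. By Proposition \ref{key} with $m=k+1$, for fixed $t$ and $h$,
\begin{equation}\label{top}
\beta_{k+1}(B_h(\cdot,t+h))\to0\quad\text{in $\nu^j_{t+h}$-measure.}
\end{equation}

\subsection{Choice of the potential}\label{ss1}

Monotonicity alone does not make $\Omega$ almost constant along $\nu^j$, since $\nu^j$ changes with $j$. We instead minimize $\Omega$ over all measures, and then isolate the part of an almost minimizer that is near the basepoint. The second step is a concentration-compactness argument in the sense of Lions \cite{Li}.

\begin{proposition}\label{choice}
There are conjugate heat flows $\mu^j$ of $g_j$, defined on $[0,L_j]$ with $L_j\to\infty$, so that \\
1. $\Omega(\mu^j_t)$ converges to a finite constant, uniformly on compact subsets of $(0,\infty)$. \\
2. $\nu^j_t\ll\mu^j_t$ for every $t\in(0,1)$. \\
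3. For each $\eps>0$ there is a $t\in(0,1)$ at which $\mu^j_t$ has escaping mass at most $\eps$.
\end{proposition}
\begin{proof}
For an unrescaled time $T\ge3$, let $\Omega_*(T)$ be the infimum of $\Omega$ over all measures on that slice. It is nondecreasing by Theorem \ref{mono}. Proposition \ref{key}, with $m=k$, bounds it from above along a sequence of times going to infinity. So it has a finite limit $\Omega_\infty$. Choose a conjugate heat flow $\hat\mu^j$ of $g_j$ on $[0,j]$ with $\Omega(\hat\mu^j_j)\le\Omega_\infty+1/j$. Then
\begin{equation}\label{almostmin}
\Omega(\hat\mu^j_{t_j})\to\Omega_\infty\quad\text{whenever $t_j\le j$ and $s_jt_j\to\infty$.}
\end{equation}

Given $t\in(0,1)$, take $t_j\ge t$ and $\mu_j^\circ$ from Proposition \ref{key}. We claim that
\begin{equation}\label{mass}
\liminf_{j\to\infty}\hat\mu^j_{t_j}(B_j(t_j,r))>0\quad\text{for some $r$.}
\end{equation}
If not, then along a subsequence $\hat\mu^j_{t_j}$ and $\mu_j^\circ$ concentrate on disjoint sets. Apply Lemma \ref{split} to the decomposition of $\eps\mu_j^\circ+(1-\eps)\hat\mu^j_{t_j}$ into its two summands. Here $I_\chi\to\ent(\eps)$, so
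\[
\Omega_\infty\le C\eps+(1-\eps)\Omega_\infty-\tfrac12\ent(\eps).
\]
This is false for small $\eps$, which proves (\ref{mass}).

We may assume that $\theta_{l,r}=\lim_j\hat\mu^j_{1/l}(B_j(1/l,r))$ exists for all integers $l,r\ge2$. Put $\theta_l=\lim_r\theta_{l,r}$ and $\theta=\limsup_l\theta_l$. By a diagonal argument there are $a_j\to0$ and $r_j\to\infty$, with $s_ja_j\to\infty$, so that the $\hat\mu^j_{a_j}$-measures of $B_j(a_j,r_j)$ and $B_j(a_j,2r_j)$ both tend to $\theta$.

Take an $r_j^{-1}$-Lipschitz function at time $a_j$ that decreases from $1-r_j^{-1}$ on the first ball to $r_j^{-1}$ outside the second. Let $\psi_j$ be its evolution by the heat equation. Its $\nu^j$-mean tends to one and $|\nabla\psi_j|\le r_j^{-1}$. So for each $r$, we have $\psi_j\to1$ on $B_j(t,r)$, uniformly in $t\in[a_j,1)$. Its $\hat\mu^j$-mean tends to $\theta$. By (\ref{mass}), $\theta>0$.

Put $L_j=\min(j,r_j)$. Since $\Box(\psi_j(1-\psi_j))=2|\nabla\psi_j|^2$, the mean of $\psi_j(1-\psi_j)$ at time $L_j$ tends to zero. At this time put $\chi_j=\sin^2(\frac\pi2\psi_j)$. Then $L_jJ_{\chi_j}\le\pi^2L_jr_j^{-2}\to0$. Extend $\chi_j$ to earlier times so that $\chi_j\hat\mu^j$ solves the conjugate heat equation. The integral
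\[
\int\big(\psi_j(1-\chi_j)+\chi_j(1-\psi_j)\big)\,d\hat\mu^j_t
\]
is independent of $t\in[a_j,L_j]$ and tends to zero. Its integrand dominates both $|\chi_j-\psi_j|$ and $\min(\chi_j,1-\chi_j)$. Hence $I_{\chi_j}\to\ent(\theta)$ at both ends of the interval.

Let $\mu^j$ and $\check\mu^j$ be the normalizations of $\chi_j\hat\mu^j$ and $(1-\chi_j)\hat\mu^j$. By Lemma \ref{split} and (\ref{almostmin}), the weighted average of $\Omega(\mu^j)$ and $\Omega(\check\mu^j)$ is at least $\Omega_\infty+\frac12\ent(\theta)-o(1)$ at time $a_j$, and at most $\Omega_\infty+\frac12\ent(\theta)+o(1)$ at time $L_j$. Both terms are nondecreasing and bounded below, and $\theta>0$. This gives part 1.

On each ball $B_j(t,r)$, the measure $\mu^j_t$ differs from $\theta^{-1}\hat\mu^j_t$ by $o(1)$. So (\ref{mass}) holds for $\mu^j$, and Lemma \ref{contig} gives part 2. The escaping mass of $\mu^j_{1/l}$ is $1-\theta_l/\theta$, which gives part 3.
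\end{proof}

\begin{lemma}\label{inherit}
We have $\rk(\mu)\ge k$. For fixed $t>0$, $H(\mu^j_t)\le(\frac k2+o(1))\log s_j$.
\end{lemma}
\begin{proof}
By Lemma \ref{rk} and (\ref{HF}), neither $\rk(\mu)$ nor $\limsup_jH(\mu^j_t)/\log s_j$ depends on $t$. Given $\eps$, we compute them with $t$ and $t+\delta$ earlier than the time in Proposition \ref{choice}.3. By Lemma \ref{contig}, for large $j$ and at all times in $[t,t+\delta]$, a set of sufficiently small $\nu^j$-measure has $\mu^j$-measure at most $2\eps$.

From $\rk(\nu)\ge k$ and (\ref{top}), the average of $\int(1-\beta_k)\,d\nu^j_{t+h}$ over $h$, taken as in (\ref{rank}), tends to zero as $j\to\infty$ and then $\sigma\to0$. So for most $h$, the set $\{\beta_k<1-\eps\}$ has $\mu^j_{t+h}$-measure at most $2\eps$. Thus $\rk(\mu)\ge k(1-\eps)(1-2\eps)$.

Let $E_j$ be the set where the potential of $\nu^j_t$ is at most $\log V_j+\sqrt{\log s_j}$. The potential has bounded variance, so $\nu^j_t(E_j)\to1$. Hence $\mu^j_t(E_j)\ge1-2\eps$ for large $j$. The unrescaled volume of $E_j$ is at most $s_j^{k/2+o(1)}$, and that of $M$ is $O(s_j^{n/2})$. Jensen's inequality on $E_j$ and on its complement gives $H(\mu^j_t)\le(\frac k2+n\eps+o(1))\log s_j$. Now let $\eps\to0$.
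\end{proof}

\subsection{The soliton equation}\label{ss2}

Hereafter $f$, $S$, $\Phi$ and the norms refer to $\mu^j$, and we often drop the index $j$. Put
\[
A=-2tS,\qquad\tau=\log t .
\]
We write $\int_a^b\cdots d\tau$ for the integral over $t\in[a,b]$. We will show that the mean of $|A|^2$ is asymptotically at most $k$, while $A\ge1$ on a $k$-dimensional subspace.

\begin{proposition}\label{budget}
There is a $\kappa\le k$ so that $\int_a^b\|A\|^2d\tau\to\kappa\log(b/a)$ for all $0<a<b<\infty$.
\end{proposition}
\begin{proof}
We may assume that the measures $\|A\|^2d\tau$ converge weakly on $(0,\infty)$. Proposition \ref{choice}.1 says that
\begin{equation}\label{eq}
\Phi(b,\sigma_j(b))-\Phi(a,\sigma_j(a))=\frac14\int_a^b\|A\|^2d\tau+o(1).
\end{equation}
Let $\zeta>-\frac12$ be smooth on $[a,b]$ and put $\lambda=\int_a^b\zeta\,d\tau$. Apply (\ref{transport}) to $\sigma(t)=\sigma_j(t)\exp(-\int_t^b\zeta\,d\tau)$. As $j\to\infty$, we have $\sigma'\to0$ and $t\sigma'/\sigma\to\frac12+\zeta$ uniformly. Hence
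\begin{equation}\label{ineq}
\Phi(b,\sigma_j(b))-\Phi(a,e^{-\lambda}\sigma_j(a))\le\frac14\int_a^b\frac{\|A\|^2}{1+2\zeta}\,d\tau+o(1).
\end{equation}
First take $\lambda=0$. Replace $\zeta$ by $\pm\eps\zeta$, compare with (\ref{eq}) and let $\eps\to0$. The limit measure annihilates every $\zeta$ of mean zero, so it is $\kappa\,d\tau$ for a constant $\kappa$.

Next, take $\zeta$ to be a constant $\eps>0$. Then (\ref{eq}) and (\ref{ineq}) give
\begin{equation}\label{kap}
\frac{\kappa\lambda}{2(1+2\eps)}\le\Phi(a,e^{-\lambda}\sigma_j(a))-\Phi(a,\sigma_j(a))+o(1).
\end{equation}
Put $T=s_ja$ and define $p$ by $T^p-1=e^{-\lambda}(\sqrt T-1)$. Then $\frac1{4p}-\frac12=(\lambda+o(1))/\log T$. The difference on the right-hand side of (\ref{kap}) equals
\[
\Big(\frac1{4p}-\frac12\Big)(H+aF)+\Omega(\mu^j_a)-\Omega_p(\mu^j_a).
\]
By Lemma \ref{inherit}, Proposition \ref{choice}.1 and Theorem \ref{mono}, this is at most $\frac12k\lambda+C+o(1)$, with $C$ independent of $\lambda$. Let $j\to\infty$, then $b\to\infty$, so that $\lambda\to\infty$, and finally $\eps\to0$. We obtain $\kappa\le k$.
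\end{proof}

Fix $[a,b]\subset(0,\infty)$ and write $\iint$ for $\int_a^b\int_M\cdots d\mu^j_t\,d\tau$. For $0<\sigma<\delta<a/2$, let $\operatorname{av}$ denote the average over $h\in[\sigma,\delta]$ with respect to $dh/h$.

\begin{proposition}\label{soliton}
1. Given $\eps>0$, we can choose $\delta$ arbitrarily small, and then $\sigma$, so that
\[
\limsup_{j\to\infty}\ \operatorname{av}\iint|A-B_h|^2\le\limsup_{j\to\infty}\ \operatorname{av}\iint(k-\tr B_h)\le\eps .
\]
2. If $u_j$ are functions for which $\iint(|\nabla u_j|^4+|\Delta_fu_j|^2)$ is bounded then
\[
\lim_{j\to\infty}\iint|(g-A)(\nabla u_j,\nabla u_j)|=0 .
\]
\end{proposition}
\begin{proof}
Take a channel at time $b$ that realizes $\Phi(b,\sigma_j(b))$ to within $1/j$. Evolve it backward as in Proposition \ref{var}, with $\sigma_j(t)$ as the scale. By (\ref{square}), (\ref{mean}) and the inequality $c\le t$,
\[
\frac d{dt}\Big(\frac12(H+tF)-I+\sigma_jJ\Big)\ge\frac{\sigma_j'}{2\sigma_j}\Big\|2\sigma_j\cJ+\frac{\sigma_j(1+\sigma_j')}{\sigma_j'}S\Big\|^2 .
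\]
The quantity being differentiated is at least $\Omega(\mu^j_t)$, and is within $1/j$ of it at $t=b$. By Proposition \ref{choice}.1, its total increase on $[a,b]$ tends to zero, and the channel is optimal to within $o(1)$ at every $t\in[a,b]$. Since $t\sigma_j'/\sigma_j\to\frac12$ and $\sigma'_j\to0$, it follows that $\iint|2\sigma_j\cJ-A|^2\to0$. Lemma \ref{opt} now gives, for all $t\in[a,b]$ and $u\in C^\infty(M)$,
\begin{equation}\label{lower}
\int(g-A)(\nabla u,\nabla u)\,d\mu^j_t\le\eps_j(t)\|\nabla u\|_4^2+\eps_j'\|\Delta_fu\|^2,
\end{equation}
where $\eps_j\to0$ in $L^2([a,b])$ and the constants $\eps_j'$ tend to zero.

We apply this to the map $U:M\to L^2(M,\dvol_{g_j(t-h)})$ given by $U(x)=\sqrt{K(x,t;\cdot,t-h)}$. If $U_i$ are its components in an orthonormal basis then
\[
B_h=8h\sum_i\nabla U_i\otimes\nabla U_i .
\]
For fixed $s$, the function $Y=\int|\nabla_x\log K|^2d\nu_{x,t;s}$ satisfies
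\[
Y\le\frac n{2(t-s)},\qquad\Box Y=-2\int|\nabla_x^2\log K|^2\,d\nu_{x,t;s}.
\]
Integrate the second relation against $\mu^j_t$ over $t\in[s+\sigma,s+\delta]$, and then over $s$. Along with Proposition \ref{known}.3 and the bound on $\|\nabla f\|$, this shows that $\operatorname{av}\iint|\Delta_fU|^2$ is bounded independently of $j$.

Use (\ref{lower}) with $u=\sum_{i\le N}\xi_iU_i$, where the $\xi_i$ are independent standard Gaussians. The expectation of $\|\nabla u\|_4^2$ is at most $\sqrt3\sup|\nabla U|^2\le n/\sigma$. Taking expectations and letting $N\to\infty$,
\[
\operatorname{av}\iint(\tr B_h-\langle A,B_h\rangle)\le o(1).
\]
As $|B_h|^2\le\tr B_h$, Proposition \ref{budget} gives the first inequality of part 1. For the second, note that $\iint\tr B_h=\int_a^b\Lambda_j(t,h)\,d\tau+O(\delta)$. The claim then follows from $\rk(\mu)\ge k$ and Fatou's lemma.

Since $B_h\le g$, part 1 implies that the positive part $(A-g)_+$ tends to zero in $L^2$. We have
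\[
|(g-A)(\nabla u,\nabla u)|\le(g-A)(\nabla u,\nabla u)+2|(A-g)_+|\,|\nabla u|^2,
\]
so part 2 follows from (\ref{lower}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss3}

We work in the fixed-measure gauge, so that $\mu^j$ does not depend on time. Put $\hat g=g_j(t)/t$ and let $\hat d_\tau$ be its distance function. With $A$ regarded as an endomorphism, $\partial_\tau\hat g=\hat g((A-1)\cdot,\cdot)$.

\begin{lemma}\label{lip}
Let $\tau_1,\tau_2\in\R$. Let $\phi_j:M\to[0,r]$ be $1$-Lipschitz with respect to $\hat d_{\tau_1}$. Then
\[
\big(|\phi_j(x)-\phi_j(y)|-\hat d_{\tau_2}(x,y)\big)_+\to0\quad\text{in $\mu^j\otimes\mu^j$-measure.}
\]
\end{lemma}
\begin{proof}
We may assume that $\phi_j$ is smooth. In this proof, gradients and Laplacians are those of $\hat g$, unless otherwise indicated.

Consider a solution of $\partial_\tau u=\eps\Delta_fu$ on a bounded interval, where $0<|\eps|\le1$. It runs forward if $\eps>0$ and backward if $\eps<0$. Suppose that initially $0\le u\le r$ and $\|\nabla u\|$ is bounded independently of $j$. Put $e=|\nabla u|^2$ and $Z=\langle(1-A)\nabla u,\nabla u\rangle$. Then
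\begin{equation}\label{slow}
\partial_\tau e=\eps\left(\Delta_fe-2|\nabla^2u|^2+e-Z\right)+Z,\qquad\frac d{d\tau}\int e\,d\mu=-2\eps\|\Delta_fu\|^2+\int Z\,d\mu .
\end{equation}
Integration by parts and Bochner's formula give
\[
\|\nabla u\|_4^2\le r\left(\|\Delta_fu\|+2\|\nabla^2u\|\right),\qquad\|\nabla^2u\|^2\le\|\Delta_fu\|^2+\tfrac12\|A\|\,\|\nabla u\|_4^2 .
\]
So $\|\nabla u\|_4^2\le C(\|\Delta_fu\|+\|A\|)$. Also $\int|Z|\,d\mu\le(1+\|A\|)\|\nabla u\|_4^2$. The second equation in (\ref{slow}) now bounds $\int(\|\Delta_fu\|^2+\|\nabla u\|_4^4)\,d\tau$ by a constant that depends on $\eps$ but not on $j$. By Proposition \ref{soliton}.2, $Z\to0$ in $L^1(d\mu\,d\tau)$.

Returning to (\ref{slow}), we find that $\int e\,d\mu$ and $|\eps|\int\|\Delta_fu\|^2d\tau$ are at most $C+o(1)$, with $C$ independent of $\eps$. Thus over an interval of length $\ell$, the function $u$ changes by at most $C\sqrt{|\eps|\ell}+o(1)$ in $L^2$. By the first equation, $\int(e-1)_+\,d\mu$ grows by at most $C|\eps|\ell+o(1)$.

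Fix a small $\delta>0$. Start from $\phi_j$ at time $\tau_1$ and let $\eps\to0$ slowly with $j$. We obtain functions $u_j:M\to[0,r]$ at time $\tau_2-2\delta$ with
\[
\|u_j-\phi_j\|\to0,\qquad\int(|\nabla u_j|^2-1)_+\,d\mu\to0 .
\]
Continue $u_j$ to time $\tau_2$ with $\eps=1$, that is, by the heat equation. Then $\|u_j(\tau_2)-\phi_j\|\le C\sqrt\delta+o(1)$.

The function $v_j=(\exp(\tau_2-2\delta)|\nabla u_j|_{g_j}^2-1)_+$ is a subsolution of the heat equation, and its mean tends to zero. At time $\tau_2-\delta$ it is bounded independently of $j$. From then on it lies below a bounded positive solution whose mean tends to zero. By Proposition \ref{known}.4, for $x$ outside a set of measure $o(1)$, we have $v_j\le o(1)$ on the whole $\hat d_{\tau_2}$-ball of radius $r$ around $x$. For such $x$ and all $y$,
\[
|u_j(x,\tau_2)-u_j(y,\tau_2)|\le(\exp(\delta)+o(1))\,\hat d_{\tau_2}(x,y).
\]
Letting $\delta\to0$ proves the lemma.
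\end{proof}

We now show that $\mu^j_t$ has no escaping mass for any $t\in(0,1)$. By Proposition \ref{choice}.2, there are $r_0$ and $c>0$ with $\mu^j_t(B_j(t,r_0))\ge c$ for large $j$. Given $\eps<c/4$, Proposition \ref{choice}.3 provides a time $t'$ and sets of measure at least $1-2\eps$ whose diameters at time $t'$ are bounded. They meet $B_j(t,r_0)$ in measure at least $c/2$. Apply Lemma \ref{lip}, from time $t$ to time $t'$, to the distance from $z_j(t)$ truncated at a large height. It follows that $\mu^j_t(B_j(t,r))\ge1-2\eps-o(1)$ for some $r$. As $\eps$ is arbitrary, no mass escapes.

By Lemma \ref{contig}, we now have
\begin{equation}\label{equiv}
\mu^j_t\ll\nu^j_t\quad\text{and}\quad\nu^j_t\ll\mu^j_t\quad\text{for all $t\in(0,1)$.}
\end{equation}
Suppose that $X_t$ is defined. In the space where the measures $\nu^j_t$ converge, (\ref{equiv}) shows that the measures $\mu^j_t$ are tight, and that each of their weak limits has support $X_t$.

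Let $t_1$ and $t_2$ be two such times. By tightness, for each $\eps>0$ a bounded number of $\eps$-balls at time $t_1$ covers all but $\eps$ of the measure $\mu^j$. Apply Lemma \ref{lip} to the truncated distance functions from their centers. We find that $(\hat d_{\tau_1}-\hat d_{\tau_2})_+\to0$ in measure. By symmetry,
\[
\hat d_{\tau_1}-\hat d_{\tau_2}\to0\quad\text{in $\mu^j\otimes\mu^j$-measure.}
\]
Pass to a subsequence for which $(M,\hat d_{\tau_1},\mu^j)$ converges, and call the limit $(X,d,\mu)$. Any subsequential limit of $(M,\hat d_{\tau_2},\mu^j)$ has the same distributions of distance matrices as $X$. By Gromov's reconstruction theorem \cite[Chapter $3\frac12$]{G2}, it is isomorphic to $(X,d,\mu)$. Its underlying metric space is $(X_{t_2},t_2^{-1/2}d_{t_2})$. This proves (a).

For (b), take $[a,b]\subset(0,1)$. Let $P_h$ be a measurable choice of projection onto the span of the top $k$ eigenvectors of $B_h$. Then
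\[
|B_h-P_h|^2\le k-\tr B_h+2n\beta_{k+1}.
\]
By (\ref{top}), (\ref{equiv}) and Proposition \ref{soliton}.1, we have $\limsup_j\operatorname{av}\iint|A-P_h|^2\le4\eps$. Choosing a suitable $h$ for each $j$, and letting $\eps\to0$ slowly, gives (\ref{sol}).

Finally, uniformly bounded solutions $u_j$ of the heat equation on $[a/2,b]$ have uniformly bounded gradients on $[a,b]$, and $\iint|\nabla^2u_j|^2$ is bounded. So Proposition \ref{soliton}.2 applies to them. With (\ref{sol}), it gives $\iint(g-P_j)(\nabla u_j,\nabla u_j)\to0$. This completes the proof of Theorem \ref{main}.

\section{Slow Volume Growth and Universal Covers}\label{s6}

In this section we prove Corollary \ref{cor2}. We first show that all of the rescaled heat kernels concentrate at one point, and then pass to the universal cover $\widetilde M$. Let $s_j\to\infty$ be arbitrary. Volumes and kernels are now those of $g_j$. Unless otherwise stated, balls are taken at time $\frac12$. The results of \cite{BH,BC,BS} hold on $\widetilde M$, since it is complete with bounded curvature on compact time intervals \cite[Appendix A]{BF}.

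\begin{lemma}\label{dens}
Let $t\in(\frac12,1]$. Let $U$ be a ball of radius $r$ in $M$ or $\widetilde M$ with $\nu_{x,t;1/2}(U)\ge\frac12$. Then $K(x,t;\cdot,\frac12)\le C(n,t,r)/\vol(U)$.
\end{lemma}
\begin{proof}
Put $h=t-\frac12$ and let $z$ be a center of $\nu_{x,t;1/2}$. Then $U$ lies in a ball of bounded radius around $z$. Let $\cN$ denote the pointed Nash entropy, which is nonincreasing in the scale. Theorems 7.1 and 8.1 and Corollary 5.11 of \cite{BH} give, respectively,
\[
K(x,t;\cdot,\tfrac12)\le Ce^{-\cN_{x,t}(h)},\qquad\vol(U)\le Ce^{\cN_{z,1/2}(h/2)},\qquad\cN_{z,1/2}(\tfrac h2)\le\cN_{x,t}(\tfrac{3h}2)+C .
\]
The lemma follows.
\end{proof}

\begin{proposition}\label{point}
Suppose that $\vol(M,g(t))=o(t^{1/2})$. For each $t\in(\frac12,1]$ there are $z_j\in M$ and $\eps_j\to0$ so that $\nu_{x,t;1/2}(B(z_j,\eps_j))\ge1-\eps_j$ for all $x\in M$.
\end{proposition}
\begin{proof}
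For fixed $h\in(0,\frac12]$ we have $\sup_M|B_h(\cdot,\frac12+h)|\to0$. Otherwise, Lemma \ref{test} with $m=1$ and Theorem \ref{mono} would give measures with unrescaled entropy at least $\frac12\log s_j-C$, which contradicts the volume bound.

By (\ref{dD}), for the conjugate heat kernel based at $(x,t)$ we then have $D(\frac12,\sigma)\to0$, for each $\sigma$ and uniformly in $x$. By Pinsker's inequality, $\nu_{x,t;1/2}$ is close in total variation to some $\nu_{y,1/2+\sigma;1/2}$. As $\sigma$ is arbitrary, there are $\delta_j\to0$ and points $z(x)$ with $\nu_{x,t;1/2}(B(z(x),\delta_j))\ge1-\delta_j$.

It remains to show that the diameter of $\{z(x)\}_{x\in M}$ tends to zero. Suppose that, along a subsequence, it is larger than some $\eps\in(0,1)$. If $x'$ is sufficiently near $x$ then $d(z(x),z(x'))\le2\delta_j$. Since $M$ is connected, for any $N$ and large $j$ we can find $N$ disjoint balls $B(z(x_i),\delta_j)$ inside one ball $U$ of radius $2$. By Lemma \ref{dens}, each has volume at least $\vol(U)/(2C)$. This is impossible for $N>2C$.
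\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use a theorem of Breuillard, Green and Tao \cite[Corollary 11.2]{BGT}, in the way that they use it to prove a Margulis lemma. It says that for each $C_1$ there is an $N\ge2$ with the following property. Suppose that a group is generated by a finite symmetric set $\Sigma$ containing the identity, and that $\Sigma^N\subset E$ for a finite set $E$ with $|E^2|\le C_1|E|$. Then the group is virtually nilpotent.

Put $\rho=4\sqrt{C_n}+1$ and $C_1=2C(n,1,5\rho)$, with the constant of Lemma \ref{dens}. Take the corresponding $N$. Apply Proposition \ref{point} with $t=\frac12+N^{-2}$. The same points $z_j$ work for $t=1$, because the kernels based at time $1$ are averages of those based at time $\frac12+N^{-2}$.

Let $h$ be $N^{-2}$ or $\frac12$, and let $\tilde x\in\widetilde M$. The ball of radius $2\sqrt{C_nh}$ around a center of $\nu_{\tilde x,1/2+h;1/2}$ has measure at least $\frac34$. So for large $j$ its projection meets $B(z_j,\sqrt h)$. Fix a lift $\tilde z$ of $z_j$. We conclude that
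\begin{equation}\label{lift}
\nu_{\tilde x,1/2+h;1/2}\big(B(\gamma\tilde z,\rho\sqrt h)\big)>\tfrac12\quad\text{for some $\gamma\in\pi_1(M)$.}
\end{equation}

First take $h=\frac12$. Lemma \ref{dens} gives $\vol B(\tilde z,5\rho)\le C_1\vol B(\tilde z,\rho)$. Put $E=\{\gamma:d(\tilde z,\gamma\tilde z)\le2\rho\}$. A maximal subset of $E^2\tilde z$ with mutual distances greater than $2\rho$ has at most $C_1$ points. Hence $|E^2|\le C_1|E|$.

Next take $h=N^{-2}$. For each $\gamma$, the points $\tilde x$ that satisfy the inequality in (\ref{lift}) form a nonempty open set $U_\gamma$. These sets cover $\widetilde M$. If $U_\gamma$ meets $U_{\gamma'}$ then $\gamma^{-1}\gamma'$ lies in $\Sigma=\{\gamma:d(\tilde z,\gamma\tilde z)\le2\rho/N\}$. As $\widetilde M$ is connected, $\Sigma$ generates $\pi_1(M)$. Since $\Sigma^N\subset E$, the group $\pi_1(M)$ is virtually nilpotent.

Now suppose that $M$ is aspherical. By Guth's theorem \cite{Gu}, the universal cover of $(M,g_j(1))$ contains a unit ball of volume at least $c(n)$. Let $\tilde x_j$ be its center. By \cite[Theorem 8.1]{BH}, $\cN_{\tilde x_j,1}(\frac12)$ is bounded below. Under this condition, Bamler \cite[Section 2.1]{BS} shows that a subsequence of the pointed flows converges, that the regular part of each earlier slice of the limit has full measure, and that the metrics and conjugate heat kernels converge smoothly there.

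Hence there are $r>0$ and $\tilde y_j\in\widetilde M$ so that on $B(\tilde y_j,2r)$ the curvature is bounded, while the injectivity radius and $K(\tilde x_j,1;\cdot,\frac12)$ are bounded below. Let $x_j$ and $y_j$ be the projections to $M$. For each $\eps>0$, every $\eps$-ball centered in $B(y_j,r)$ has $\nu_{x_j,1;1/2}$-measure bounded below. By Proposition \ref{point}, the diameter of $B(y_j,r)$ tends to zero. As $M$ is connected, this ball is all of $M$.

Thus, along a subsequence, the metrics $g_j(\frac12)$ have bounded curvature and diameter tending to zero. Since the sequence $s_j$ was arbitrary, the curvature of $g(t)$ is $O(t^{-1})$ and its diameter is $o(t^{1/2})$. So $M$ is almost flat, and it is diffeomorphic to an infranilmanifold by the theorem of Gromov and Ruh \cite{G1,Ruh}.
\end{proof}

\end{document}
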